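\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
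\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\underline{Step #1:} #2\\}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{The density of states of the Anderson model on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Anderson model on a strip with finitely many potential values, we show that the density of states is absolutely continuous where the smallest positive Lyapunov exponent is less than the entropy of a slice, and singular where it is greater. We also show that its Fourier transform has power decay, for every width and every bounded non-constant disorder.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of the density of states of a random Schr\"odinger operator on a strip, when the law of the potential has no regularity of its own. Fix a width $W\geq1$ and a compactly supported probability measure $\mu$ on $\R$ which is not a Dirac mass. The Anderson model is the operator on $\ell^2(\Z,\R^W)$ given by
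\[
(H\psi)(n)=\psi(n+1)+\psi(n-1)+V_n\psi(n),\qquad V_n=V^0+\diag(v_{n,1},\dots,v_{n,W}),
\]
where $V^0$ is the adjacency matrix of the path $\{1,\dots,W\}$ and the $v_{n,i}$ are independent with law $\mu$. Its density of states is the probability measure $\varrho$ defined by $\int f\dd\varrho=\frac1W\E\tr f(H)(0,0)$. At an energy $E\in\R$, the transfer matrices
\[
g_n=\begin{pmatrix}E-V_n&-1\\1&0\end{pmatrix}
\]
have positive Lyapunov exponents $\gamma_1>\dots>\gamma_W$. We write $\gamma=\gamma(E)$ for the smallest one. The main result is the following.

\begin{theorem}[Transition from absolute continuity to singularity]\label{thm:main}
Let $W\geq2$. Assume that $\mu$ is finitely supported, and let
\[
h=-W\sum_v\mu(v)\log\mu(v)
\]
be the entropy of one slice of the potential. Then $\varrho$ is absolutely continuous on $\{E\mid\gamma(E)<h\}$ and singular on $\{E\mid\gamma(E)>h\}$.
\end{theorem}

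On a strip, the density of states is known to be smooth under regularity assumptions on $\mu$, see Klein and Speis \cite{KS}. For finitely supported $\mu$, the best result we know of is the H\"older continuity of the integrated density of states, due to Klein, Lacroix and Speis \cite{KLS}. The question goes back to the Bernoulli model on the line, whose density of states is singular at large coupling, by Carmona, Klein and Martinelli \cite{CKM} and Martinelli and Micheli \cite{MM}. At small coupling and away from exceptional energies, Bourgain \cite{B12} and Hart and Vir\'ag \cite{HV} obtained H\"older exponents close to one on the line, and Bourgain \cite{B14} obtained smoothness for certain algebraic couplings. Theorem~\ref{thm:main} requires neither small coupling nor any arithmetic condition.

The second result holds on both sides of the transition.

\begin{theorem}[Fourier decay of the density of states]\label{thm:decay}
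Let $W\geq1$, and let $\mu$ be compactly supported and not a Dirac mass. There exist $C,c>0$ such that
\[
\forall t\in\R,\qquad\abs{\widehat\varrho(t)}=\frac1W\bigl\lvert\E\tr e^{itH}(0,0)\bigr\rvert\leq C(1+\abs t)^{-c}.
\]
\end{theorem}

For a singular density of states of this model, even the convergence $\widehat\varrho(t)\to0$ appears to be new, already on the line. The closest result is that of Leclerc \cite{Leclerc} on the Fibonacci Hamiltonian. An application to the Bernoulli model on wide strips is given in \S\ref{ss:bernoulli}.

\bigskip

The two proofs run as follows.
\begin{enumerate}[label=(\arabic*)]
\item Once the potential is fixed in a large box, a typical eigenvalue has the form $E_1+a_+X_++a_-X_-$ up to a small error. The variables $X_\pm$ are independent one-dimensional projections of the Furstenberg measure.
\item Zooming in on $X_\pm$ multiplies it by a random number, which is essentially a product of many independent factors. The sum-product phenomenon gives Fourier decay for this product, and Theorem~\ref{thm:decay} follows.
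\item The same estimate in the algebra $\R\oplus\R$ shows that the logarithm of the multiplier has bounded density at exponentially small scales.
\item Using the multiplier as a random parameter, we show that $X_\pm$ has dimension at least $\min\{1,h/2\gamma\}$ for $\varrho$-almost every energy.
\item If $\gamma<h$, the two dimensions add up to more than one, and averaging over the multiplier once more gives absolute continuity.
\end{enumerate}

\bigskip

Steps (2) and (3) rest on the idea of He and de Saxc\'e \cite{HdS}: rescale the law of a random matrix product by its Lyapunov exponent, prove non-concentration near affine subspaces of an algebra, and deduce Fourier decay from a sum-product theorem in that algebra. Additive convolutions then turn this decay into regularity. The way we cut products into blocks comes from Bourgain and Dyatlov \cite{BD} and from Li \cite{Li}. At a fixed energy, the results of Section~\ref{sc:sumprod} are essentially contained in \cite{Li}. We prove them because we need constants that are uniform in the energy.

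\smallskip

Step (4) follows the entropy scheme of Hochman and Solomyak \cite{HS} and of B\'ar\'any, Hochman and Rapaport \cite{BHR}. These works use exponential separation, which is not known at typical energies. Separation was recently dispensed with for self-similar measures on the line \cite{OAI}, by collecting entropy from blocks placed at different depths. We also place blocks at different depths, but the gain in entropy comes from the random multiplier. Averaging over scales in order to apply Marstrand's theorem is an idea used by Hochman and Shmerkin \cite{HSh}. Its combination with $L^1$ norms of Littlewood--Paley pieces, as in step (5), appears in the work of Algom, Rodriguez Hertz and Wang \cite{ARW} on convolutions of self-conformal measures.

\begin{notation}
Energies range over a fixed interval $I=[-I_0,I_0]$ with $I_0\geq2\norm H+1$, and constants are uniform on $I$ unless an energy has been fixed. Most arguments involve a large integer $n$ (sometimes called $m$) and a small tolerance $\eps>0$. We write $X\lesssim Y$, or $X=\tO(Y)$, if $\abs X\leq e^{C\eps n}Y$ for large $n$, with $C$ independent of $\eps$. We write $X\sim Y$ if $X\lesssim Y\lesssim X$. An event is \emph{likely} if it fails with probability at most $Ce^{-cn}$, where $C,c>0$ may depend on $\eps$. Polynomially many such events, with the same constants, are simultaneously likely. Fourier transforms are taken without the factor $2\pi$.
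\end{notation}

\section{Sum-product and the multipliers of the random walk}\label{sc:sumprod}

In this section we prove two regularity statements for products of transfer matrices, Theorems~\ref{thm:chart} and \ref{thm:mult} below.

Let $G$ be the group preserving $\omega((p,q),(p',q'))=\ip{p,q'}-\ip{q,p'}$ on $\R^W\oplus\R^W$, and let $K=G\cap\mathrm O(2W)$. By Gol'dsheid and Margulis \cite{GM}, see also \cite{KLS}, the support of the law of $g_1$ generates a Zariski dense subgroup of $G$ for every $E$. Consequently the gaps
\[
\beta_j=\gamma_j-\gamma_{j+1}\quad(j<W),\qquad\beta_W=2\gamma
\]
are positive. Put $g_{(s,t]}=g_{s+1}\dotsm g_t$. A random matrix has \emph{length} $n$ if it has the law of $g_{(0,n]}$. With $L_*=\R^W\oplus0$, the Lagrangian $L_t=\lim_ng_{(t,n]}L_*$ exists almost surely. Its law $\nu=\nu_E$ is the Furstenberg measure.

Order the standard basis as $(e_1,\dots,e_{2W})=(p_1,\dots,p_W,q_W,\dots,q_1)$, and set $\be_j=e_1\wedge\dots\wedge e_j$ and $\be_j'=\be_{j-1}\wedge e_{j+1}$. For $j\leq W$, the span $U_j$ of $G\be_j$ is irreducible. The leading minors $\Delta_j(g)=\ip{\be_j,g\be_j}$ satisfy $\Delta_0=1$ and $\Delta_{W+1}=\Delta_{W-1}$. A bold letter $\bL$ denotes a unit Pl\"ucker vector of the subspace $L$. Define
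\[
\sx_j(x)=\frac{\ip{\be_j',x}}{\ip{\be_j,x}},\qquad\sx(L)=\sx_W(\bL),\qquad\tau(g)=\frac{\Delta_{W-1}(g)}{\Delta_W(g)}.
\]
If $L$ is the graph of a symmetric matrix $M$, then $\sx(L)=M_{WW}$.

\begin{theorem}[Fourier decay of the projections]\label{thm:chart}
There exist $C,c>0$ such that for $\abs\xi\geq1$ and $A\in G$ with $\norm A\leq\abs\xi^c$,
\[
\Bigl\lvert\int e^{i\xi\sx(AL)}\dd\nu(L)\Bigr\rvert\leq C\abs\xi^{-c}.
\]
\end{theorem}

\begin{theorem}[Regularity of the multiplier]\label{thm:mult}
There exist $C,\eta>0$ such that, if $g$ has length $n$, then for all $k,k'\in K$, $t\in\R$ and $\delta\geq e^{-\eta n}$,
\[
\Pb\bigl(\log\abs{\tau(kgk')}\in[t,t+\delta]\bigr)\leq C\delta.
\]
\end{theorem}

\subsection{Large deviations and non-concentration}
Write Cartan decompositions as $g=k_gd_gk_g'$, with $d_g$ diagonal and decreasing. Note that $g^{-1}=J^{-1}g^TJ$ for a fixed $J\in K$. The next two lemmas are standard.

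\begin{lemma}[Uniform large deviations]\label{lm:ld}
Let $U$ be an irreducible subrepresentation of a tensor power of $\R^{2W}$. Its top Lyapunov exponent $\lambda_U$ is continuous in $E$. If $g$ has length $n$ and $x,y\in U$ are unit vectors, it is likely that
\[
\norm g_U\sim\abs{\ip{y,gx}}\sim e^{\lambda_Un}.
\]
\end{lemma}

\begin{proof}
At a fixed energy, $\frac1n\E\log\norm{gx}$ converges to $\lambda_U$ uniformly in $x$ \cite[Theorem~4.28]{BQ}. Choose $n_0$ for which the error is less than $\eps$. The same expectation changes by less than $\eps$ at nearby energies. Azuma's inequality for blocks of length $n_0$ and the compactness of $I$ give the continuity of $\lambda_U$ and the estimate for $\norm{gx}$. The estimates for $\norm g_U$ and $\norm{g^Ty}$ follow in the same way.

In particular $\beta=\min\{1,\inf_{E,j}\beta_j\}$ is positive, and it is likely that the $j$-th singular value of $g$ is $\sim e^{\gamma_jn}$ for all $j\leq W$. We then call $g$ \emph{typical}. If $\bv$ is a unit highest weight vector of $U$, a typical $g$ satisfies
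\begin{equation}\label{eq:rank1}
gx=\norm g_U\bigl(\ip{\bv,k_g'x}\,k_g\bv+\tO(e^{-\beta n})\bigr).
\end{equation}
Hence it is likely that $\abs{\ip{\bv,k_g'x}}\sim1$ and $\abs{\ip{y,k_g\bv}}\sim1$, which gives the estimate for $\ip{y,gx}$.
\end{proof}

We abbreviate $\lambda_j=\lambda_{U_j}=\gamma_1+\dots+\gamma_j$. A \emph{flag} is a tuple $x=(k\be_j)_{j\leq W}$, $k\in K$, taken up to signs. A \emph{form} in several flags is a polynomial $\Xi$ which is homogeneous in each of their components. We write $\norm\Xi$ for the supremum of $\abs\Xi$ on flags.

\begin{lemma}[Non-concentration on subvarieties]\label{lm:forms}
Let $\Xi\neq0$ be a form in a bounded number of flags, of bounded degree. Evaluate it at independent flags, each the image of a fixed flag by $g$, $g^T$ or $g^{-1}$, with $g$ of length at least $n$. There exist $C,\kappa>0$ such that
\[
\forall r\geq e^{-n},\qquad\Pb(\abs\Xi\leq r\norm\Xi)\leq Cr^\kappa.
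\]
For flags with stationary laws, this holds for all $r>0$.
\end{lemma}

\begin{proof}
A form in one flag can be written $\ip{y,\bigotimes_jx_j^{\otimes d_j}}$. The tensors $\bigotimes_jx_j^{\otimes d_j}$ span an irreducible representation $U$, and we may take $y\in U$ with $\norm y\asymp\norm\Xi$. Condition on all but the last $\lfloor\log\frac1r\rfloor$ matrices that act, and apply Lemma~\ref{lm:ld}. For several flags, freeze the first at a value where $\norm\Xi$ is attained, apply induction to the others with $r^{1/2}$, and then vary the first. The stationary case follows by conditioning.
\end{proof}

\subsection{Fourier decay for products of multipliers}
We use the following case of the Fourier decay theorem for multiplicative convolutions. It is due to Bourgain \cite{B10} for $d=1$ and to Li \cite{LiSP} for general $d$. The present wording follows from \cite[Theorem~2.1]{HdS2}, which extends \cite[Theorem~2.1]{HdS} to semisimple algebras. The hypothesis on determinants made there is automatic here, since the non-invertible elements form a union of hyperplanes.

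\begin{theorem}[Fourier decay of multiplicative convolutions]\label{thm:sp}
Endow $\R^d$ with the coordinatewise product. Given $\kappa>0$, there exist $s\geq1$ and $\eps_0>0$ such that the following holds for small $\delta>0$. Let $X_1,\dots,X_s$ be independent random vectors in $B(0,\delta^{-\eps_0})$. Assume that for $r\in[\delta,1]$, each $X_i$ lies within $r$ of any given affine hyperplane with probability at most $\delta^{-\eps_0}r^\kappa$. Then $\abs{\E e^{i\ip{\zeta,X_1\dotsm X_s}}}\leq\delta^{\eps_0}$ whenever $\norm\zeta=\delta^{-1}$.
\end{theorem}

Let $\mathcal J=\{W-1,W\}\setminus\{0\}$. For $b$ of length $m$, define the rescaled multiplier $\st(b)\in\R^{\mathcal J}$ by
\[
\st_j(b)=e^{\beta_jm}\,\Delta_{j-1}(b)\Delta_{j+1}(b)\Delta_j(b)^{-2}.
\]
Thus $\st_W=e^{2\gamma m}\tau^2$. For fixed $k,k'\in K$, it is likely that $\abs{\st_j(kbk')}\sim1$.

\begin{lemma}\label{lm:char}
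Let $\chi=\prod_{j\leq W}\Delta_j^{n_j}$, with integers $n_j$ not all zero. There exist $C,\kappa>0$ such that for $b$ of length $m$, $k,k'\in K$, $t\in\R$ and $r\geq e^{-m}$,
\[
\Pb\bigl(\log\abs{\chi(kbk')}\in[t,t+r]\bigr)\leq Cr^\kappa.
\]
\end{lemma}

\begin{proof}
If $x,y$ are independent and $x',y'$ are independent copies, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\abs{\E f(x,y)}^4\leq\E\,f(x,y)\overline{f(x',y)}\,\overline{f(x,y')}f(x',y').
\end{equation}
Cut $b$ into two halves, so that $\Delta_j(kbk')=\ip{y_j,x_j}$ with $x,y$ independent, and let $f$ be the indicator function of our event. If all four events occur, then
\[
\Bigl\lvert\prod_j\Bigl(\frac{\ip{y_j,x_j}\ip{y_j',x_j'}}{\ip{y_j,x_j'}\ip{y_j',x_j}}\Bigr)^{n_j}\Bigr\rvert=1+O(r).
\]
This product is unchanged when the vectors are normalized. Write it as $\Xi_1/\Xi_2$, where $\Xi_1,\Xi_2$ are monomials in the scalar products. Then $\Xi_1^2-\Xi_2^2=O(r)$.

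This form is not zero. Indeed, take $j$ with $n_j\neq0$, let $y$ be the standard flag, let $x$ be obtained from $y$ by replacing $\be_j$ with $\be_j'$, and take $x',y'$ generic. Exactly one of $\Xi_1,\Xi_2$ then vanishes. Lemma~\ref{lm:forms} gives the result for $r\geq e^{-\lfloor m/2\rfloor}$, and the full range follows on decreasing $\kappa$.
\end{proof}

\begin{proposition}[Fourier decay for the multipliers]\label{pr:osc}
There exist $s\geq1$ and $C,c>0$ such that, for $b_1,\dots,b_s$ independent of length $m$ and any $k_l,k_l'\in K$,
\[
\Bigl\lvert\E\exp\Bigl(i\Bigl\langle\zeta,\prod_{l=1}^s\st(k_lb_lk_l')\Bigr\rangle\Bigr)\Bigr\rvert\leq Ce^{-cm}\qquad\text{if }e^{\beta m/20}\leq\norm\zeta\leq e^{\beta m}.
\]
\end{proposition}

\begin{proof}
Condition each factor on the likely event that its coordinates are $\sim1$ in absolute value. By Lemma~\ref{lm:char}, a coordinate, or the ratio of the two coordinates, falls in a given interval of length $r\geq e^{-m}$ with probability $\lesssim r^\kappa$.

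Suppose $W\geq2$. We claim that a product $XY$ of two factors satisfies $\abs{\ip{u,XY}-t}\leq r$ with probability $\lesssim r^{\kappa/8}$, for every unit vector $u=(u_1,u_2)$ and every $t$. If $\min\abs{u_i}\leq r^{1/4}$, this event confines one coordinate to an interval of length $\lesssim r^{1/4}$, and the claim holds. Otherwise, the square of its probability is at most the probability that it holds for both $XY$ and $XY'$, where $Y'$ is an independent copy of $Y$. Outside an event of probability $\lesssim r^{\kappa/4}$,
\[
\abs{\det(uY,uY')}=\abs{u_1u_2}\,\abs{Y_1Y_2'-Y_2Y_1'}\gtrsim r^{1/2}.
\]
The two conditions then confine $X$ to a set of diameter $\lesssim r^{1/2}$, which proves the claim.

Now take $\eps$ small and apply Theorem~\ref{thm:sp}, with $\delta=\norm\zeta^{-1}$, to the products of consecutive pairs of factors. If $W=1$, the theorem applies to the factors themselves.
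\end{proof}

\subsection{Cutting a product into blocks}
Let $s\geq1$ be fixed, and consider
\[
w=f_0b_1f_1\dotsm b_sf_s,\qquad\tilde b_l=k'_{f_{l-1}}b_lk_{f_l},\qquad k=k'_{f_s},
\]
where the $2s+1$ factors are independent of length $m$. Fix $j\in\mathcal J$, vectors $x,x',y,y'\in U_j$ of norm $\sim1$, and $Y\in\wedge^2U_j$ of norm $\lesssim1$. We claim that it is likely that
\begin{equation}\label{eq:factor}
\frac{\ip{Y,w(x\wedge x')}}{\ip{y,wx}\ip{y',wx'}}
=e^{-(2s+1)\beta_jm}\Bigl(Z\bigl(\sx_j(kx')-\sx_j(kx)\bigr)\prod_l\st_j(\tilde b_l)+\tO(e^{-\beta m})\Bigr),
\end{equation}
where $Z$ depends only on $Y,y,y'$ and the $f_l$, and $\abs Z\sim\abs{\ip{Y,k_{f_0}(\be_j\wedge\be_j')}}$.

To see this, note that \eqref{eq:rank1} also holds on $\wedge^2(\wedge^j\R^{2W})$ with $\bv=\be_j\wedge\be_j'$, because the top singular value of a typical matrix is simple there, with the same gap. Replace every $f_l$ by its rank one approximation, in the numerator and in the denominator. Each $b_l$ then contributes the factor $\ip{\bv,\tilde b_l\bv}$. This is $\Delta_j(\tilde b_l)$ for $\bv=\be_j$, and it is $\Delta_{j-1}(\tilde b_l)\Delta_{j+1}(\tilde b_l)$ for $\bv=\be_j\wedge\be_j'$, by the Desnanot--Jacobi identity. By Lemma~\ref{lm:ld} and its proof, both main terms in the denominator are likely to be $\sim e^{(2s+1)\lambda_jm}$. This proves \eqref{eq:factor}.

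The argument also allows $x=k^{-1}\be_j$. Make this choice with $j=W$, $x'=\bL$, $y=y'=A^T\be_W$ and $Y=A^T(\be_W\wedge\be_W')$, where $\norm A\lesssim1$. Since $Y$ lies in the irreducible representation with highest weight vector $\be_W\wedge\be_W'$, it is likely that $\abs Z\sim1$ and
\begin{equation}\label{eq:zoom}
\sx(AwL)=c(w)+e^{-2(2s+1)\gamma m}\Bigl(Z\,\sx(kL)\prod_l\st_W(\tilde b_l)+\tO(e^{-\beta m})\Bigr),
\end{equation}
where $c(w)$ does not depend on $L$.

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
Take $s$ from Proposition~\ref{pr:osc}. For large $\abs\xi$, choose $m\asymp\log\abs\xi$ with $\abs\xi e^{-2(2s+1)\gamma m}\in[e^{\beta m/10},e^{\beta m/5}]$. If $c$ is small, then $\norm A\lesssim1$. By stationarity and the Cauchy--Schwarz inequality, the square of the modulus of the integral is at most
\[
\E\exp\bigl(i\xi(\sx(AwL)-\sx(AwL'))\bigr),
\]
where $L,L'$ are independent with law $\nu$. Insert \eqref{eq:zoom}. By Lemma~\ref{lm:forms}, it is likely that $\abs{\sx(kL)-\sx(kL')}\sim1$. Condition on $L$, $L'$ and the $f_l$, and apply Proposition~\ref{pr:osc}.
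\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $\Phi_n(\xi)$ be the supremum over $k,k'\in K$ of $\bigl\lvert\E\abs{\tau(kgk')}^{i\xi}\bigr\rvert$, where the integrand is zero if one of the two minors vanishes. Conditioning on one matrix shows that $\Phi_n$ is non-increasing in $n$.

Take $s$ from Proposition~\ref{pr:osc} and put $\beta_*=\min_{j\in\mathcal J}\beta_j$. Choose $m$ with $\abs\xi e^{-(2s+1)\beta_*m}\in[e^{\beta m/10},e^{\beta m/5}]$. Write $g=bwb'$ with $b,b'$ of length $m$, and apply \eqref{eq:box} to $b,b'$, conditionally on $w$. By the Cauchy--Binet formula, the fourth power of the modulus of the expectation is at most
\[
\E\,\abs{1+\theta_{W-1}}^{i\xi}\abs{1+\theta_W}^{-i\xi}+O(e^{-cm}),\qquad
\theta_j=\frac{\ip{y_j\wedge y_j',w(x_j\wedge x_j')}}{\ip{y_j',wx_j}\ip{y_j,wx_j'}},
\]
with $\theta_0=0$. Here $x,x',y,y'$ are independent random flags as in Lemma~\ref{lm:forms}. By that lemma, the factors $Z$ and $\sx_j(kx_j')-\sx_j(kx_j)$ in \eqref{eq:factor} are likely to be $\sim1$ in absolute value. The phase is then $\xi(\theta_{W-1}-\theta_W)$ up to an exponentially small error, and Proposition~\ref{pr:osc} applies conditionally on the flags and the $f_l$. Hence
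\[
\Phi_n(\xi)\leq C\abs\xi^{-c}\qquad\text{for }n\geq C\log\abs\xi.
\]

Next, cut a matrix of length $3n$ into three equal blocks and apply \eqref{eq:rank1} to the middle one. Given that block, $\log\abs\tau$ is likely to be exponentially close to a sum of two independent terms of the same kind, plus a constant. Therefore
\[
\Phi_{3n}(\xi)\leq\Phi_n(\xi)^2+C(1+\abs\xi)e^{-cn}.
\]
After a bounded number of iterations, $\Phi_n(\xi)\leq C(1+\abs\xi)^{-2}$ for $\abs\xi\leq e^{\eta n}$. By Esseen's inequality, the probability in the theorem is at most $C\delta\int_{-1/\delta}^{1/\delta}\Phi_n\leq C\delta$.
\end{proof}

\section{Eigenvalues as sums of independent terms}\label{sc:eigen}

We now relate the density of states to the projections studied above. For an interval $\Lambda\subset\Z$, let $H_\Lambda$ be the restriction of $H$, and let $\sG_\Lambda(i,j;z)$ be the $W\times W$ blocks of $(z-H_\Lambda)^{-1}$. If $0\in\Lambda$, define $\sigma_\Lambda$ by $\int f\dd\sigma_\Lambda=\frac1W\tr f(H_\Lambda)(0,0)$.

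\begin{proposition}[Local structure of the density of states]\label{pr:structure}
For small $\eps>0$ and every $n$, one can construct on one probability space
\begin{enumerate}[label=(\roman*)]
\item a variable $X$ with law $\varrho$;
\item a potential on $[-n,n]$, an eigenvalue $E_1$ sampled from $\sigma_{[-n,n]}$, and $a_\pm>0$ and $A_\pm\in G$ depending only on these;
\item Lagrangians $L_\pm$ which, given the data in (ii), are independent with law $\nu_{E_1}$,
\end{enumerate}
so that, with $\gamma=\gamma(E_1)$, it is likely that $a_\pm\sim e^{-2\gamma n}$, $\norm{A_\pm}\lesssim1$, and
\[
X=E_1+a_+\sx(A_+L_+)+a_-\sx(A_-L_-)+\tO(e^{-2\gamma n-\beta n/2}).
\]
\end{proposition}

In this section, a \emph{box of size $n$} is an interval $[-a,b]$ with $n\leq a,b\leq Dn$. The number $D$ is arbitrary but fixed, and constants may depend on it.

\subsection{The Green function}
If $\psi$ solves $H\psi=E\psi$, then $\Psi_t=(\psi(t),\psi(t+1))$ satisfies $g_t\Psi_t=\Psi_{t-1}$. It follows that
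\begin{equation}\label{eq:weyl}
g_{(0,p]}=\begin{pmatrix}P&*\\Q&*\end{pmatrix}\quad\Longrightarrow\quad\sG_{[1,p]}(1,1)=QP^{-1},\quad\sG_{[1,p]}(p,1)=P^{-1}.
\end{equation}
Call an interval $\Lambda$ \emph{regular} at $E$ if $\norm{\sG_\Lambda(i,j;E)}\leq e^{\eps n-\gamma\abs{i-j}}$ for all $i,j\in\Lambda$.

\begin{lemma}\label{lm:green}
An interval of length comparable to $n$ is likely to be regular at any given $E$. If it is, then
\begin{equation}\label{eq:stable}
\norm{\sG_\Lambda(i,j;z)-\sG_\Lambda(i,j;E)}\lesssim\abs{z-E}e^{-\gamma\abs{i-j}}\qquad\text{for }\abs{z-E}\leq e^{-2\eps n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=[1,p]$. It is likely that $\abs{\Delta_W(g_{(0,p]})}\gtrsim e^{\lambda_Wp}$, and that $\norm{\wedge^lg_{(j,i]}}\lesssim e^{\lambda_l(i-j)}$ for all $0\leq j\leq i\leq p$ and $l\leq W$. Let $\psi=\sG_\Lambda(\cdot,j)u$ with $\norm u=1$. Then $\Psi_j\in g_{(j,p]}L_*$ and $\Psi_j-g_j^{-1}(u,0)\in g_{(0,j]}^{-1}(0\oplus\R^W)$. The wedge product of the unit Pl\"ucker vectors of these two Lagrangians is $\gtrsim\abs{\Delta_W(g_{(0,p]})}e^{-\lambda_Wp}\gtrsim1$. Hence $\norm{\Psi_j}\lesssim1$.

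For $i\geq j$, put $L=g_{(i,p]}L_*$, which contains $\Psi_i$. The same bounds give
\[
e^{\lambda_W(i-j)}\lesssim\norm{g_{(j,i]}\bL}\leq\norm{\wedge^{W-1}g_{(j,i]}}\,\norm{\Psi_j}/\norm{\Psi_i}.
\]
So $\norm{\Psi_i}\lesssim e^{-\gamma(i-j)}$. The first assertion follows, since $\sG_\Lambda$ is symmetric and $\eps$ is arbitrary. The second follows from the Neumann series.
\end{proof}

\begin{lemma}[Finite volume approximation]\label{lm:w1}
If $\Lambda,\Lambda'$ are boxes of size $n$, then the Wasserstein distance satisfies $\E\,\mathcal W_1(\sigma_\Lambda,\sigma_{\Lambda'})\leq Ce^{-cn}$. In particular, for some $c_0>0$,
\begin{equation}\label{eq:w1}
\mathcal W_1(\E\sigma_{[-n,n]},\varrho)\leq Ce^{-c_0n}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\Lambda\subset\Lambda'$. Let $f$ be the Stieltjes transform of $\sigma_\Lambda-\sigma_{\Lambda'}$. For each $E\in I$, Lemma~\ref{lm:green} and the resolvent identity show that $\abs{f(E)}\leq e^{-cn}$ is likely. Outside $I$, we have $\abs f\leq Ce^{-cn}$ on $\R$, because the first $n$ moments of the two measures agree. The weak $L^1$ bound for Stieltjes transforms gives $\int_I\abs f^{1/2}\leq C$. By the Cauchy--Schwarz inequality, $\E\int_I\abs f^{1/4}\leq Ce^{-cn}$.

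In the upper half-plane, $\abs f^{1/4}$ is bounded by its Poisson integral, and $\abs{f(z)}\leq2/\operatorname{Im}z$. Thus $\E\abs{f(E+ir)}\leq Cr^{-2}e^{-cn}$ for $r\leq1$. Smoothing a Lipschitz test function supported in $I$ by the Poisson kernel, we get $\E\,\mathcal W_1\leq Cr^{1/2}+Cr^{-2}e^{-cn}$. Optimize in $r$. For \eqref{eq:w1}, sum over consecutive boxes.
\end{proof}

By Lemma~\ref{lm:green}, $H_{[-n,n]}$ is likely to have no eigenvalue within $2e^{-c_0n/2}$ of a given energy. With \eqref{eq:w1}, this recovers the H\"older estimate of \cite{KLS}:
\begin{equation}\label{eq:holder}
\varrho([E-r,E+r])\leq Cr^c.
\end{equation}

We say that a property holds for \emph{most eigenvalues} of $H_\Lambda$ if the expected $\sigma_\Lambda$-mass of the other eigenvalues is $O(e^{-cn})$. Lemma~\ref{lm:w1} and Markov's inequality give $c_1>0$, depending on $D$ but not on the property, such that:
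\begin{itemize}
\item[$(*)$] If a property holds for most eigenvalues of $H_\Lambda$, then most eigenvalues of $H_{\Lambda'}$ lie within $e^{-c_1n}$ of an eigenvalue of $H_\Lambda$ having that property.
\end{itemize}
Put $\ell=\lfloor\eps n\rfloor$. An eigenvalue $E$ of $H_{[-a,b]}$ is \emph{central} if $(\ell,b]$ and $[-a,-\ell)$ are regular at $E$.

\begin{lemma}\label{lm:central}
Most eigenvalues in a box of size $n$ are central.
\end{lemma}

\begin{proof}
By $(*)$ for boxes of size $\ell$, most eigenvalues are within $e^{-c_1\ell}$ of an eigenvalue of $H_{[-\ell,\ell]}$. There are $O(n)$ of the latter, and they are independent of the potential in the two outer intervals. Apply Lemma~\ref{lm:green} at each of them, with a tolerance much smaller than $c_1\eps$, and use the uniform continuity of $\gamma$.
\end{proof}

\subsection{Enlarging the box}
Let $\Lambda=[-a,b]\subset\Lambda'=[-a',b']$ be boxes of size $n$. Assume that $b'-b\geq n$, and that either $a'-a\geq n$ or $a'=a$. Fix the potential in $\Lambda$ and a central eigenvalue $E_1$ of $H_\Lambda$.

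Let $\phi_1,\dots,\phi_p$ be orthonormal eigenvectors for the eigenvalues within $e^{-2\eps n}$ of $E_1$. Let $\Theta$ be the diagonal matrix of these eigenvalues, and $\Pi$ the projection onto the span of the $\phi_i$. Let $B_+$ and $B_-$ be the $W\times p$ matrices with columns $\phi_i(b)$ and $\phi_i(-a)$, and let $B$ be the $2W\times p$ matrix obtained by stacking them. Let $Y(z)$ be the compression of $\sG^\perp(z)=(1-\Pi)\sG_\Lambda(z)$ to the two end slices, and let $Y_\pm$ be the diagonal blocks of $Y(E_1)$. Finally, let $M=M_+\oplus M_-$, where $M_+=\sG_{(b,b']}(b+1,b+1)$ and $M_-$ is defined symmetrically, with $M_-=0$ if $a'=a$. Put
\[
Z=M(1-YM)^{-1},\qquad Z_\pm=M_\pm(E_1)\bigl(1-Y_\pm M_\pm(E_1)\bigr)^{-1}.
\]
By \eqref{eq:weyl}, at the energy $E_1$,
\begin{equation}\label{eq:graph}
\text{the graph of }Z_+\text{ is }A^0g_{(b,b']}L_*,\qquad\text{where }A^0=\begin{pmatrix}1&-Y_+\\0&1\end{pmatrix}\in G,\quad\norm{A^0}\lesssim1.
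\end{equation}

\begin{lemma}[Effective equation]\label{lm:feshbach}
We have $\norm B\lesssim e^{-\gamma n}$. The following is likely, on an interval centered at $E_1$ of radius $\gtrsim1$.
\begin{enumerate}[label=(\roman*)]
\item The matrices $Z$, $(1-YM)^{-1}$ and their derivatives are $\tO(1)$. Moreover, $Z(E_1)=Z_+\oplus Z_-+\tO(e^{-\gamma n})$.
\item The map $\psi\mapsto c=(\ip{\phi_i,\psi})_i$ identifies $\ker(E-H_{\Lambda'})$ with the kernel of
\[
\mathcal K(E)=E-\Theta-B^TZ(E)B.
\]
For such $\psi$, we have $\psi=\sum c_i\phi_i+\tO(\norm B\norm c)$ and $(\psi(b),\psi(-a))=(1-YM)^{-1}Bc$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the eigenvalue of $\phi_i$ we have $\phi_i(b)=\sG_{(\ell,b]}(b,\ell+1)\phi_i(\ell)$. By centrality and \eqref{eq:stable}, this bounds $B_+$, and similarly $B_-$. The column $f=\sG^\perp(\cdot,-a;E_1)$ is $\tO(1)$, and on $(\ell,b]$ it satisfies
\[
f=\sG_{(\ell,b]}\bigl(\delta_{\ell+1}f(\ell)-\Pi(\cdot,-a)\bigr).
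\]
Hence the off-diagonal blocks of $Y(E_1)$ are $\tO(e^{-\gamma n})$.

It is likely that the components of $\Lambda'\setminus\Lambda$ are regular at $E_1$. With $g=g_{(b,b']}$, it is also likely that
\[
\abs{\det(1-Y_+M_+(E_1))}=\abs{\Delta_W(A^0g)/\Delta_W(g)}\sim1,
\]
and similarly on the left. Since $Y$, $M$ and their derivatives are $\tO(1)$ near $E_1$, (i) follows.

For (ii), put $x=(\psi(b),\psi(-a))$ and $y=(\psi(b+1),\psi(-a-1))$. Outside $\Lambda$, the eigenvalue equation determines $\psi$ from $x$, and gives $y=Mx$. Inside $\Lambda$, it says that $(E-\Theta)c=B^Ty$ and $\psi=\sum c_i\phi_i+\sG^\perp y$, with $y$ placed on the end slices. In particular $x=Bc+Yy$. Eliminating $x$ and $y$ gives the result.
\end{proof}

Eigenvalues on a strip can be multiple. The next lemma shows that the distant part of the potential splits them.

\begin{lemma}[Isolation]\label{lm:isolated}
For every $\eps>0$, most eigenvalues in a box of size $n$ are simple and at distance at least $e^{-\eps n}$ from all others.
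\end{lemma}

\begin{proof}
Let $\mathrm S(p)$ be the statement that, for every $\eps$ and $D$, most eigenvalues have at most $p$ eigenvalues within distance $e^{-\eps n}$, counted with multiplicity.

Suppose that a central $E$ has more than $2W$ eigenvalues within distance $r$. Their eigenvectors span a unit vector $\psi$ with $\psi(0)=\psi(1)=0$ and $\norm{(E-H_\Lambda)\psi}\leq r$. The recurrence relation gives $\psi=\tO(r)$ on $[-\ell,\ell]$, and regularity gives the same bound elsewhere. Hence $r\gtrsim1$, which proves $\mathrm S(2W)$.

Assume $\mathrm S(p)$ with $p\geq2$. Let $\Lambda'$ be a box of size $n'$, and let $\eps'>0$. Take $\Lambda=[-n,n]$, with $n$ a small fixed multiple of $n'$. An eigenvector of $H_\Lambda$ is determined by its value on an end slice, so $\norm B\geq e^{-Cn}$. We can therefore arrange that $e^{-\eps'n'}\leq e^{-n}\norm B^2$. Now choose $\eps$ much smaller than $c_2=\min\{c_1,\beta/2\}$. By $(*)$, most eigenvalues $E$ of $H_{\Lambda'}$ are within $e^{-c_1n}$ of a central eigenvalue $E_1$ of $H_\Lambda$ for which $\mathcal K$ has size at most $p$.

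Since $\mathcal K'=1+o(1)$, each ordered eigenvalue of $\mathcal K$ is strictly increasing and $2$-Lipschitz. If $H_{\Lambda'}$ has $p$ eigenvalues within $e^{-\eps'n'}$ of $E$, then $\mathcal K$ has size $p$ and $\norm{\mathcal K(E)}\leq2e^{-\eps'n'}$. The traceless part of
\[
\Theta+B_+^TZ_+B_++B_-^TZ_-B_-
\]
is then $\tO(e^{-c_2n}\norm B^2)$. By symmetry, assume $\norm{B_+}\geq\norm{B_-}$, and condition on $Z_-$. This traceless part is an affine function of $Z_+$. As $p\geq2$, testing on a matrix of rank one shows that its linear part has norm at least $\norm{B_+}^2/2$. By \eqref{eq:graph}, one of its entries therefore equals
\[
\ip{y,A^0g_{(b,b']}\be_W}\big/\Delta_W(A^0g_{(b,b']}),\qquad\text{with }y\in U_W,\quad\norm y\geq c\norm B^2.
\]
By Lemma~\ref{lm:ld}, this is likely to be $\gtrsim\norm B^2$ in absolute value, which contradicts the previous bound. There are $O(n)$ choices of $E_1$, so $\mathrm S(p-1)$ follows.
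\end{proof}

\begin{lemma}[Rate of decay]\label{lm:rate}
For most eigenvalues $E$ of $H_{[-n,n]}$, the normalized eigenvector satisfies $\norm{\psi(\pm n)}\sim e^{-\gamma(E)n}$.
\end{lemma}

\begin{proof}
The upper bound follows from centrality. For the lower bound, take $\Lambda=[-n,\ell]$ and $\Lambda'=[-n,n]$, with $\ell=\lfloor\eps n\rfloor$. These are boxes of size $\ell$. We apply the preceding lemmas to them with a much smaller tolerance, to which the symbols $\tO$ and $\gtrsim$ refer in this proof.

Most $E$ are within $e^{-c_1\ell}$ of a central isolated eigenvalue $E_1$ of $H_\Lambda$ whose eigenvector satisfies $\norm{\phi(0)}\geq e^{-\ell}$. The recurrence relation gives $\norm{B_+}\geq e^{-C\ell}$. Let $P,Q$ be the blocks of $g_{(\ell,n]}$ at $E_1$. Lemma~\ref{lm:feshbach} with $c=1$, together with \eqref{eq:stable} and \eqref{eq:weyl}, gives
\begin{align*}
\psi(n)&=\sG_{(\ell,n]}(n,\ell+1;E)\,\psi(\ell)\\
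&=(P-Y_+Q)^{-1}B_++\tO\bigl(e^{-c_1\ell-\gamma(n-\ell)}\norm{B_+}\bigr).
\end{align*}
The matrix $P-Y_+Q$ is the upper left block of $A^0g_{(\ell,n]}$. Let $k=\diag(O,O)\in K$, where the orthogonal matrix $O$ sends $B_+$ to $\norm{B_+}e_W$. By Cramer's rule, the last coordinate of the main term is $\norm{B_+}\tau(kA^0g_{(\ell,n]})$. By Lemma~\ref{lm:ld}, its absolute value is likely to be $\gtrsim e^{-\gamma(n-\ell)}\norm{B_+}$. The left end is treated symmetrically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:structure}]
Let $\Lambda=[-n,n]$ and $\Lambda'=[-Dn,Dn]$, where $D\geq2$ is an integer with $c_0D\geq4\max_I\gamma$. Sample $E_1$ from $\sigma_\Lambda$. It is likely that $E_1$ is central and satisfies Lemmas~\ref{lm:isolated} and \ref{lm:rate}. Then $\mathcal K$ is scalar, and Lemma~\ref{lm:feshbach} gives an eigenvalue
\[
E'=E_1+B_+^TZ_+B_++B_-^TZ_-B_-+\tO(e^{-3\gamma n})
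\]
of $H_{\Lambda'}$, with $\sigma_{\Lambda'}(\{E'\})=\sigma_\Lambda(\{E_1\})+\tO(e^{-\gamma n})$. Distinct isolated $E_1$ give distinct $E'$. So the law of $E'$ is exponentially close to $\E\sigma_{\Lambda'}$ in total variation. By \eqref{eq:w1}, there is $X$ with law $\varrho$ such that $\abs{X-E'}\leq e^{-3\gamma n}$ is likely.

Put $a_+=\norm{B_+}^2$ and $A_+=kA^0$, with $k$ as in the last proof. By \eqref{eq:graph}, $B_+^TZ_+B_+=a_+\sx(A_+g_{(n,Dn]}L_*)$. By \eqref{eq:rank1}, the Lagrangian $g_{(n,Dn]}L_*$ is likely to be within $\tO(e^{-\beta n})$ of $L_+=L_n$, and the denominator of $\sx$ is likely to be $\gtrsim1$ there. Define $a_-,A_-,L_-$ by reflection, and note that $\gamma\geq\beta/2$.
\end{proof}

\subsection{Fourier decay and singularity}
In Proposition~\ref{pr:structure}, it is likely that $\abs{X-E_1}\lesssim e^{-2\gamma n}$, by Lemma~\ref{lm:forms}.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
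By a partition of unity, it suffices to bound $\E\chi(X)e^{itX}$, where $\chi$ is smooth and $\gamma$ stays within $\eps$ of a constant $\gamma_*$ on its support. Choose $n$ with $\abs t\asymp e^{(2\gamma_*+\beta/4)n}$. Up to an exponentially small error, we may replace $\chi(X)$ by $\chi(E_1)$, and $X$ by the main term in Proposition~\ref{pr:structure}. Now $\abs{ta_+}\sim e^{\beta n/4}$ and $\norm{A_+}\lesssim1$. If $\eps$ is small, Theorem~\ref{thm:chart} bounds the expectation over $L_+$ by $Ce^{-cn}$.
\end{proof}

\begin{proof}[Proof of the singular part of Theorem~\ref{thm:main}]
This is a counting argument, as in \cite{CKM}. With probability $1-o(1)$, the potential on $[-n,n]$ belongs to a fixed set of cardinality $\lesssim e^{2hn}$, and so does $E_1$. Fix $\theta>0$. Apart from a mass $o(1)$, the restriction of $\varrho$ to $\{\gamma>h+2\theta\}$ is thus carried by $\tO(e^{2hn})$ intervals of length $\tO(e^{-2(h+\theta)n})$. For small $\eps$, their total length tends to zero.
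\end{proof}

\section{The dimension of the projections}\label{sc:dim}

From now on, $W\geq2$ and $\mu$ is finitely supported. The aim of this section is a lower bound for the dimension of the law of $\sx(kL)$, $k\in K$. We first describe this law invariantly.

Let $F$ be an isotropic subspace of dimension $W-1$, and $F^\perp$ its orthogonal for $\omega$. The quotient $Q_F=F^\perp/F$ is a Euclidean plane with area form $\omega$. A bar denotes the class of a vector in $Q_F$. Extend $\omega$ to $\wedge^W\R^{2W}$, and define $\Psi(\bF,\bL)\in L\cap F^\perp$ by
\[
\omega(v,\Psi(\bF,\bL))=\omega(\bF\wedge v,\bL),\qquad v\in\R^{2W}.
\]
This vector has norm at most one, and $\Psi$ is bilinear and $G$-equivariant. By Lemma~\ref{lm:forms}, for every unit vector $v\in Q_F$,
\begin{equation}\label{eq:transv}
\nu\bigl(\{L\mid\abs{\omega(v,\bar\Psi(\bF,\bL))}\leq r\}\bigr)\leq Cr^\kappa.
\end{equation}
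Let $\pi_F(L)$ be the line spanned by $\bar\Psi(\bF,\bL)$, and $\nu_F$ its law. For $k\in K$, the number $\sx(kL)$ is the slope of $\pi_F(L)$ in an orthonormal basis, where $F$ is spanned by $k^{-1}q_1,\dots,k^{-1}q_{W-1}$.

An element $g\in G$ induces an area preserving map $\bar g\colon Q_{g^{-1}F}\to Q_F$, and $\pi_F(gL)=\bar g\pi_{g^{-1}F}(L)$. With $d$ the sine of the angle between lines, unit vectors satisfy
\begin{equation}\label{eq:reduced}
\norm{\bar g^{-1}v}=\frac{\norm{g^{-1}(\bF\wedge v)}}{\norm{g^{-1}\bF}},\qquad d(\bar gx,\bar gy)=\frac{d(x,y)}{\norm{\bar gx}\norm{\bar gy}}.
\end{equation}
Let $\bar g^+$ be the image of the most expanded direction of $\bar g$. If $g$ has length $n$ and $L$ is independent with law $\nu$, it is thus likely that
\begin{equation}\label{eq:attract}
\norm{\bar g}\sim e^{\gamma n}\quad\text{and}\quad d(\pi_F(gL),\bar g^+)\lesssim e^{-2\gamma n}.
\end{equation}
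The Markov chain $F_t=g_{(0,t]}^{-1}F$ has a unique stationary measure $\nu'$, and so do its iterates.

For a probability measure $\lambda$ on a metric space, put
\[
\sH(\lambda,T)=-\int\log\lambda(B(x,e^{-T}))\dd\lambda(x).
\]
We use this on circles and on Riemannian manifolds with cocompact isometry group. On such a space, for $T\geq0$, there is a partition into \emph{cells} of diameter at most $e^{-T}$ whose Shannon entropy is $\sH(\lambda,T)+O(1)$ for every $\lambda$. Also $\sH(\lambda,T+S)\leq\sH(\lambda,T)+CS+O(1)$. Define
\[
\alpha(E)=\limsup_{T\to\infty}\frac1T\int\sH(\nu_F,T)\dd\nu'(F).
\]

\begin{proposition}[From entropy to non-concentration]\label{pr:frostman}
Let $\alpha'<\alpha(E_0)$. There exist $C,c>0$ such that for all $E$ near $E_0$, all $F$ and all $\delta\in(0,1)$, there is a set $\Omega_F$ with
\[
\nu_F(\Omega_F)\geq1-C\delta^c\quad\text{and}\quad\forall x,\ \nu_F(\Omega_F\cap B(x,\delta))\leq C\delta^{\alpha'}.
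\]
\end{proposition}

\begin{proposition}[Lower bound for the dimension]\label{pr:dim}
For $E$ outside a set of Hausdorff dimension zero, $\alpha(E)\geq\min\{1,h/2\gamma(E)\}$.
\end{proposition}

\subsection{From entropy to non-concentration}

\begin{proof}[Proof of Proposition~\ref{pr:frostman}]
Let $\alpha,\gamma$ be the values at $E_0$. Choose $n$ large so that, with $T=2\gamma n$, the function $f(F)=\sH(\nu_F,T)$ satisfies $\int f\dd\nu'\geq(\alpha-\eps)T$ at $E_0$. The measures $\nu_F$ have no atoms and depend continuously on $(E,F)$, so $f$ is continuous in $(E,F)$. By uniqueness of the stationary measure, there is $p_0$ such that
\begin{equation}\label{eq:ergodic}
\frac1{p_0}\sum_{i<p_0}\E f(F_{in})\geq(\alpha-2\eps)T
\end{equation}
for every starting point $F$ and all $E$ near $E_0$.

Put $r=e^{-T}$ and $r_1=e^{3\eps n}r$. We attach a level $j(F,u)$ to each $u$ of length $n$. If $\abs{\log\norm{\bar u}-\gamma n}\leq\eps n$, it is the least integer $j\geq0$ with
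\[
e^j\geq e^{4\eps n}r^{-1}\nu_F(B(\bar u^+,r_1)).
\]
Otherwise it is $\lceil Cn\rceil$, where $C$ is so large that this exceeds the other levels and $2\log\norm{\bar u}$. We claim that
\begin{equation}\label{eq:level}
\forall j,\ \forall y,\quad\E\bigl[\mathbf1_{j(F,u)=j}\norm{\bar u^{-1}y}^{-2}\bigr]\leq e^j,\qquad\text{and}\qquad\E j(F,u)\leq T-f(F)+O(\eps n),
\end{equation}
where $y$ is a unit vector. The first bound is trivial at the top level. At a lower level, $\pi_F(uL)\in B(\bar u^+,r_1/2)$ with probability $1-o(1)$ given $u$. Hence the probability that $u$ has level $j$ and that $\bar u^+$ lies in a given arc of length $r$ is at most $2re^{j-4\eps n}$. Summing over arcs and using
\[
\norm{\bar u^{-1}y}^{-2}\leq e^{2\eps n}r^{-1}\min\{1,r^2d(y,\bar u^+)^{-2}\}
\]
gives the first bound. For the second, note that with probability $1-o(1)$,
\[
j(F,u)\leq5\eps n+\log^+\bigl(r^{-1}\nu_F(B(\pi_F(uL),2r_1))\bigr),
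\]
and that the negative part of this logarithm has bounded expectation.

Now cut $g=g_{(0,pn]}$ into $p$ blocks $u_i$, with levels $j_i=j(F_{in},u_i)$, $0\leq i<p$. By \eqref{eq:ergodic}, \eqref{eq:level} and Azuma's inequality, the event $\sum j_i\leq(1-\alpha+O(\eps))Tp$ has probability $1-O(e^{-cp})$. Let $z$ be a uniformly distributed line in $Q_{F_{pn}}$. The image of the uniform measure by $\bar u$ has density $\norm{\bar u^{-1}y}^{-2}$. Apply \eqref{eq:level} to the blocks from last to first, and sum over the $(Cn)^p$ possible sequences of levels. On the above event, the law of $\bar gz$ then has density at most $e^{(1-\alpha+O(\eps))Tp}$.

Take the least $p$ with $e^{-(2\gamma-4\eps)np}\leq\delta$. By \eqref{eq:transv} and \eqref{eq:reduced}, $d(\pi_F(gL),\bar gz)\leq\delta$ with probability $1-O(e^{-cp})$. For small $\eps$, we obtain a measure $\lambda\leq\nu_F$ of mass $1-O(\delta^c)$ with $\lambda(B(x,\delta))\leq C\delta^{\alpha'}$. Take $\Omega_F=\{\mathrm d\lambda/\mathrm d\nu_F\geq1/2\}$.
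\end{proof}

\subsection{Separation of transfer matrices}
Let $d_G$ be a Riemannian distance on $G$ which is left invariant and right $K$-invariant. Let $S_F$ be the subgroup that preserves $F$ and acts trivially on $Q_F$, and put $d_F(u,u')=d_G(S_Fu,S_Fu')$. The stabilizer of $F$ acts isometrically and cocompactly on $S_F\backslash G$. For $u$ of length $n$, let $\sH_G(T)$ be the entropy at scale $e^{-T}$ of the law of $u$ for $d_G$. Let $\bar\sH(T)$ be the same entropy for $d_F$, averaged over $F$ with respect to $\nu'$.

\begin{lemma}\label{lm:sep}
For $E$ outside a set of Hausdorff dimension zero, there is a sequence $s_n=o(n^2)$ such that $\sH_G(s_n)=hn$ for large $n$.
\end{lemma}

\begin{proof}
Let $u,u'$ come from distinct potentials on $[1,n]$. We show that $d_G(u,u')\geq e^{-o(n^2)}$. After removing a common prefix, we may assume that the potentials have length $p\leq n$ and differ at a site $(1,i)$. In the notation of \eqref{eq:weyl}, put
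\[
f(z)=(QP^{-1}-Q'P'^{-1})_{ii},\qquad q(z)=f(z)\det P\det P'.
\]
The functions $f$ are locally uniformly bounded outside $I$, and $f(z)=(v_{1,i}-v_{1,i}')z^{-2}+O(z^{-3})$ uniformly at infinity. So $q$ is a polynomial of degree $O(n)$ with bounded roots, and its leading coefficient is bounded away from $0$ and $\infty$. It is also a polynomial in the entries of $u,u'$ which vanishes for $u=u'$. Hence $\abs{q(E)}\leq e^{Cn}d_G(u,u')$.

These polynomials have $e^{O(n)}$ roots in all. Outside a set of dimension zero, there is therefore $C_E$ such that $E$ is at distance at least $e^{-C_En}$ from all these roots, for large $n$.

Fix a small $r>0$. By Montel's theorem, each $f$ satisfies $\abs{f(z)}\geq c(r)>0$ at some point with $\abs{z-E}\leq r$ and $\operatorname{Im}z\geq r/2$. At this point $\norm{P^{-1}}\leq2/r$, by \eqref{eq:weyl}, and so $\abs{q(z)}\geq c(r)(r/2)^{2W}$. If $q$ has $N$ roots within $r$ of $E$, then also $\abs{q(z)}\leq C^n(2r)^N$. Thus $N\leq Cn/\abs{\log2r}$ for large $n$, and
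\[
-\log\abs{q(E)}\leq CC_En^2/\abs{\log2r}+O_r(n).
\]
Since $r$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lm:compare}
We have $\bar\sH(0)\leq2\gamma\alpha n+o(n)$. Moreover, there is $C_1$ such that, for $F$ outside a set of $\nu'$-measure $O(e^{-n})$, all possible values $u,u'$ of $g_{(0,n]}$ satisfy
\begin{equation}\label{eq:compare}
d_F(u,u')\geq e^{-C_1n}\min\{1,d_G(u,u'),d_G(u,-u')\}.
\end{equation}
In particular, $\bar\sH(T+C_1n)\geq\sH_G(T)-o(n)$ for $T\geq1$.
\end{lemma}

\begin{proof}
On the event \eqref{eq:attract}, the position of $\pi_F(uL)$ at scale $e^{-2\gamma n}$ determines the image of the unit disc by $\bar u$ up to a distortion $\tO(1)$. That image determines $S_Fu$ up to right multiplication by $K$. Hence only $\tO(1)$ unit cells are possible for $S_Fu$. The complementary event contributes $o(n)$ to the entropy, and the first assertion follows.

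Let $A=uu'^{-1}$. The map $S_Fu\mapsto u^{-1}F$ is Lipschitz, so $\norm{\bF\wedge A\bF}\leq e^{Cn}d_F(u,u')$, the wedge being taken in $\wedge^2U_{W-1}$. An endomorphism of $U_{W-1}$ that has every $\bF$ as an eigenvector is scalar. Therefore the supremum of $\norm{\bF\wedge A\bF}$ over $F$ is comparable to the distance from $A$ to the scalars, in $\operatorname{End}(U_{W-1})$. By considering $\operatorname{Ad}(A)$, we see that this distance is at least $e^{-Cn}$ times the minimum in \eqref{eq:compare}. Apply Lemma~\ref{lm:forms} with $r=e^{-C'n}$, where $C'$ is large enough for a union bound over the $e^{O(n)}$ pairs.
\end{proof}

\subsection{Gaining entropy from the multiplier}

\begin{proof}[Proof of Proposition~\ref{pr:dim}]
Fix $E$ as in Lemma~\ref{lm:sep}, and suppose that $\alpha<1$ and $h_0=h-2\gamma\alpha>0$. We shall show that $\nu_F$ has too much entropy in a long range of scales.

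\step{1}{Choose blocks that carry the unused entropy.}
Fix an integer $q_1$ with $(1-\alpha)q_1\geq5$, and then an integer $q_0\geq2$ with $2\gamma q_1\leq\min\{\beta,\eta\}q_0$. For an integer $m\asymp n$ to be chosen, put
\[
M=2\gamma m,\qquad\ell=q_0m,\qquad\delta=e^{-q_1M}.
\]
Let $C_2$ be a large integer. We distinguish two cases.

\emph{First case:} $\sH_G(6q_0\gamma C_2n)\leq hn-h_0n/2$. Take $m=C_2n$. By Lemma~\ref{lm:sep} and the pigeonhole principle, there is a set $\cD$ of integers in $[3q_0,o(n)]$, all congruent modulo $3q_0+1$, such that
\[
\sum_{d\in\cD}\bigl(\sH_G((d+1)M)-\sH_G(dM)\bigr)\geq cn.
\]

\emph{Second case:} the opposite inequality holds. Take $m=\lfloor\eps_1n\rfloor$, with $\eps_1$ so small that $\bar\sH(3q_0M)\leq2\gamma\alpha n+h_0n/4$. By Lemma~\ref{lm:compare}, there is a bounded integer $d\geq3q_0$ with $\bar\sH((d+1)M)-\bar\sH(dM)\geq cn$. Put $\cD=\{d\}$.

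The tolerance $\eps$ is chosen after all these constants. Let $N_0=m\max\cD+n$ and $N_1=n\sqrt{N_0}$. Then $N_1=o(n^2)$ and $N_1/N_0\to\infty$. Fix an integer $N\in[N_0,N_1]$, and put $T=2\gamma N$. For $d\in\cD$, set
\[
t_d=N-dm,\qquad u_d=g_{(t_d-n,t_d]},\qquad r_d=e^{-dM}=e^{2\gamma t_d-T}.
\]
We call $u_d$ a \emph{block}, and the interval $(t_d,t_d+3\ell]$ its \emph{connector}. The blocks and connectors occupy disjoint subintervals of $[1,N]$.

\step{2}{Resample the blocks and the tail.}
Let $F$ have law $\nu'$, independently of the potential $V$, and let $X=\pi_F(L_0)$. Distances between values of $u_d$ are measured with $d_G$ in the first case, and with $d_{F_{t_d-n}}$ in the second. Let $\mathcal G$ be generated by $F$, by the potential on $[1,N]$ outside the blocks, and by the cell of each $u_d$ at scale $r_d$. Let $V'$ be a copy of $V$ which is conditionally independent given $\mathcal G$. Primed symbols refer to $V'$.

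Given $(F,V)$, write $e^{-\mathcal I}$ for the probability that $u_d'$ is within $r_de^{-M}$ of $u_d$ for all $d$. Then $\mathcal I$ is a sum of independent variables in $[0,Cn]$, one for each block. By Step 1, and since $\abs\cD=o(n)$, we have $\E\mathcal I\geq cn$. Its variance is at most $Cn\,\E\mathcal I$. The Paley--Zygmund inequality gives $c_2>0$, independent of $\eps$, with
\begin{equation}\label{eq:pz}
\Pb(\mathcal I\geq c_2n)\geq c_2.
\end{equation}

Choose $\Psi_0\in L_0\cap F^\perp$ with $\norm{\bar\Psi_0}=1$, and let $\Psi_t=g_{(0,t]}^{-1}\Psi_0\in L_t\cap F_t^\perp$. Let $\cA$ be the event that, for all $0\leq t\leq N$:
\begin{enumerate}[label=(\alph*)]
\item $\norm{\Psi(\bF_t,\bL_t)}\sim1$ and $\norm{\Psi_t}\sim\norm{\bar\Psi_t}\sim e^{-\gamma t}$;
\item for $p\in\{\ell,3\ell\}$, the matrix $g=g_{(t,t+p]}$ is typical, $\norm{g\bL_{t+p}}\sim e^{\lambda_Wp}$, and $\norm{g^{-1}\bF_t}\sim e^{\lambda_{W-1}p}$;
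\item $F_t$ satisfies \eqref{eq:compare};
\item $\pi_{F_N}(L_N)\in\Omega_{F_N}$, where $\Omega$ is given by Proposition~\ref{pr:frostman} with $\alpha'=\alpha-\eps$.
\end{enumerate}
Then $\Pb(\cA)=1-o(1)$. Indeed, (b), (c) and (d) are likely. By \eqref{eq:transv}, condition (a) reduces to $\norm{\bar g_{(0,t]}}\sim e^{\gamma t}$. Now the logarithms of the numerator and denominator in the first formula of \eqref{eq:reduced} each differ by $O(1)$ from their linear drift plus a martingale with bounded increments; this is the classical solution of the cohomological equation, see \cite{BQclt}. As $N=o(n^2)$, Doob's inequality gives the claim.

Write $u_d'=u_d\xi_d$ in the first case. In the second, choose $\xi_d$ closest to $1$ such that $u_d\xi_d\in S_{F_{t_d-n}}u_d'$. In both cases $\norm{\xi_d-1}\leq Cr_d$. The Wronskian $\omega(\Psi_t,\Psi_t')$ is constant between blocks, and $S_F$ acts trivially on $Q_F$. Therefore
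\begin{equation}\label{eq:wronski}
\pm d(X,X')=\omega(\Psi_0,\Psi_0')=\sum_{d\in\cD}w_d+\omega(\Psi_N,\Psi_N'),\qquad w_d=\omega\bigl(\Psi_{t_d},(\xi_d-1)\Psi_{t_d}'\bigr).
\end{equation}
On $\cA\cap\cA'$, every term on the right is $\tO(e^{-T})$, and so $d(X,X')\lesssim e^{-T}$.

\step{3}{Vary the middle of a connector.}
By (b) and \eqref{eq:rank1}, on $\cA$ the matrix $g_{(t,t+\ell]}$ determines $L_t$ and $F_{t+\ell}$ up to $\tO(e^{-\beta\ell})$, which is $\tO(\delta)$.

Write the product over the connector of $u_d$ as $b=b_1b_2b_3$, with factors of length $\ell$, and put $\tau=\tau(k_{b_1}'b_2k_{b_3})$. Consider two potentials in $\cA$ that differ only inside $b_2$, and mark the second by a tilde. We claim that, for a suitable choice of the sign of $\tilde\Psi_0$,
\begin{equation}\label{eq:vary}
\tilde\Psi_t=\tO(\delta e^{-\gamma t})+
\begin{cases}\Psi_t&\text{if }t\leq t_d,\\(\tilde\tau/\tau)\Psi_t&\text{if }t_d+3\ell\leq t\leq N.\end{cases}
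\end{equation}
In each of the two ranges, one of $F_t,L_t$ is unchanged and the other moves by $\tO(\delta)$. By (a), the directions of $\Psi_t$ and $\tilde\Psi_t$ agree up to $\tO(\delta)$. The same bounded matrices act on both vectors, so their approximate ratio changes by a factor $1+\tO(\delta)$ at each step, and hence over the whole range. It remains to compare the two ranges. For some scalar $c$,
\[
\Psi_{t_d}=c\,\Psi(\bF_{t_d},b\bL_{t_d+3\ell}),\qquad\Psi_{t_d+3\ell}=c\,\Psi(b^{-1}\bF_{t_d},\bL_{t_d+3\ell}).
\]
Apply \eqref{eq:rank1} to $b_1$ and $b_3$, and use (b). Up to a relative error $\tO(\delta)$, the vectors $b\bL_{t_d+3\ell}$ and $b^{-1}\bF_{t_d}$ depend on $b_2$ only through the factors $\Delta_W(k_{b_1}'b_2k_{b_3})$ and $\Delta_{W-1}(k_{b_1}'b_2k_{b_3})$ respectively. This proves \eqref{eq:vary}.

\step{4}{Bound the probability of a collision.}
A \emph{collision} is the event that $\cA\cap\cA'$ holds and $d(X,X')\leq\delta e^{-T}$. Condition on $F$, on $V$, and on the restriction of $V'$ to $[1,N]$. By \eqref{eq:reduced} and (a), a collision confines $\pi_{F_N'}(L_N')$ to a set of diameter $\lesssim\delta$. By (d),
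\begin{equation}\label{eq:basic}
\Pb\bigl(\text{collision}\mid F,V,V'|_{[1,N]}\bigr)\lesssim\delta^\alpha.
\end{equation}
We claim that, for some $c_3>0$ independent of $\eps$,
\begin{equation}\label{eq:gain}
\Pb(\text{collision and }\mathcal I\geq c_2n)\lesssim\delta^\alpha e^{-c_3n}.
\end{equation}

The event that every $u_d'$ is within $r_de^{-M}$ of $u_d$ contributes $\tO(\delta^\alpha e^{-c_2n})$, by \eqref{eq:basic}. So suppose that this fails for some $d$, and write $t=t_d$. Then $\xi_d$ is at distance at least $r_de^{-2M}$ from $S_{F_t}$. In the first case this follows from (c), provided $2\gamma C_2\geq C_1$.

The Lie algebra of $S_{F_t}$ consists of those $\xi$ for which the quadratic form $\omega(v,\xi v)$ vanishes on $F_t^\perp$. Since $r_d\leq e^{-6M}$, the form $q(v)=\omega(v,\xi_dv)$ has norm at least $cr_de^{-2M}$ on $F_t^\perp$. Every line of $F_t^\perp$ outside $F_t$ is spanned by some $\Psi(\bF_t,\bL)$, so $q(\Psi(\bF_t,\cdot))$ is a form of comparable norm. Moreover, $L_t$ is independent of $F_t$ and $\xi_d$. By Lemma~\ref{lm:forms},
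\begin{equation}\label{eq:displace}
\abs{q(\Psi(\bF_t,\bL_t))}\geq r_de^{-3M}
\end{equation}
outside an event of probability $O(e^{-\kappa M})$. This exceptional event is determined by the conditioning in \eqref{eq:basic}. Summed over $d$, it contributes $\tO(\delta^\alpha e^{-\kappa M})$.

On $\cA\cap\cA'$, the Lagrangians $L_t,L_t'$ are within $\tO(\delta)$ of each other. Also $F_t'=\xi_d^{-1}u_d^{-1}F_{t-n}'$. The spaces $F_{t-n},F_{t-n}'$ are equal in the second case. In the first case they are within $\tO(\delta)$, and $u_d^{-1}$ is $e^M$-Lipschitz if $C_2$ is large. So the directions of $\Psi_t$ and $\Psi_t'$ agree up to $\tO(e^{-4M})$, and \eqref{eq:displace} gives $\abs{w_d}\gtrsim e^{-T-3M}$. For small $\eps$, there is thus $d'\in\cD$ such that
\[
\Sigma_1=\sum_{d\geq d'}w_d\qquad\text{satisfies}\qquad\abs{\Sigma_1}\geq e^{-T-4M}.
\]

Let $\Sigma_2$ be the sum of the other terms in \eqref{eq:wronski}. Condition on everything except the middle third $b_2$ of the connector of $u_{d'}$, which is common to $V$ and $V'$. Suppose that two values of $b_2$ both give a collision with $\abs{\Sigma_1}\geq e^{-T-4M}$. Applying \eqref{eq:vary} to $\Psi$ and to $\Psi'$, we find
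\[
\Sigma_1+\Sigma_2=\tO(\delta e^{-T}),\qquad\Sigma_1+(\tilde\tau/\tau)^2\Sigma_2=\tO(\delta e^{-T}).
\]
Hence $\log\abs\tau$ is confined to an interval of length $\lesssim\delta e^{4M}$. By Theorem~\ref{thm:mult}, this has probability $\lesssim\delta e^{4M}\leq\delta^\alpha e^{-M}$. Summing over $d'$ proves \eqref{eq:gain}.

\step{5}{Convert the collision bound into entropy.}
Take nested partitions of the projective line of $Q_F$ into cells at scales $e^{-T}$ and $\delta e^{-T}$. Let $\mathcal P,\mathcal Q$ be the cells containing $X$. Let $\mathcal P^*,\mathcal Q^*$ equal these on $\cA$, and a dummy symbol elsewhere. Put $p=\Pb(\text{collision}\mid F,V)$.

By \eqref{eq:basic}, $p\lesssim\delta^\alpha$. By \eqref{eq:pz}, \eqref{eq:gain} and Markov's inequality, $p\lesssim\delta^\alpha e^{-c_3n/2}$ on a subset of $\cA$ of probability at least $c_2/2$. Writing $\Ent$ for Shannon entropy, we get
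\[
\Ent(\mathcal Q^*\mid\mathcal G)\geq\E[\mathbf1_\cA\log(1/p)]\geq\alpha q_1M+c_2c_3n/4-O(\eps n).
\]
On the other hand, $\Ent(\mathcal P^*\mid\mathcal G)=O(\eps n)$ by the last sentence of Step 2. Since
\[
\Ent(\mathcal Q\mid\mathcal P,F)\geq\Ent(\mathcal Q^*\mid\mathcal P^*,F)\geq\Ent(\mathcal Q^*\mid\mathcal G)-\Ent(\mathcal P^*\mid\mathcal G),
\]
we obtain, for small $\eps$, large $n$, and some fixed $c_4>0$,
\[
\int\bigl(\sH(\nu_F,T+q_1M)-\sH(\nu_F,T)\bigr)\dd\nu'(F)\geq(\alpha+c_4)q_1M.
\]
Sum this over $N\in[N_0,N_1]$ in steps of $q_1m$. As $N_1/N_0\to\infty$, the definition of $\alpha$ gives $\alpha\geq\alpha+c_4$, a contradiction.
\end{proof}

\section{Absolute continuity}\label{sc:ac}

We now complete the proof of Theorem~\ref{thm:main}. Fix a Schwartz function $\varphi$ whose Fourier transform is supported in $\{\frac12\leq\abs\xi\leq2\}$ and generates a dyadic partition of unity. Put $\varphi_R(x)=R\varphi(Rx)$. If two random variables are within $\theta/R$ of each other with probability $1-\theta$, then the convolutions of their laws with $\varphi_R$ differ by $O(\theta)$ in $L^1$.

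\begin{proposition}[Smoothing by a sum of two projections]\label{pr:smooth}
Assume that $\alpha(E_0)>1/2$. There exist $C,c>0$ such that the following holds for all $E$ near $E_0$ and $R\geq1$. Let $a_\pm\in[R^{-c},R^c]$ and $\norm{A_\pm}\leq R^c$, and let $L_\pm$ be independent with law $\nu_E$. Then the law $\vartheta$ of $a_+\sx(A_+L_+)+a_-\sx(A_-L_-)$ satisfies
\[
\norm{\varphi_R*\vartheta}_1\leq CR^{-c}.
\]
\end{proposition}

\begin{proof}
Fix $\alpha'\in(1/2,\alpha(E_0))$ and put $\eta_1=\min\{\beta,\eta\}/2$. Choose $m$ with $R\asymp e^{(6\gamma+\eta_1)m}$, and let $\delta=e^{-\eta_1m}$. For small $c$, we have $a_\pm\sim1$ and $\norm{A_\pm}\lesssim1$.

Consider one of the two terms, and drop the subscript. Write $L=wL'$ with $w=f_0b_1f_1$, and apply \eqref{eq:zoom} with $s=1$. It is likely that
\[
a\,\sx(AL)=a\,c(w)+S\,\sx(kL')+\tO(R^{-1}e^{-\beta m/2}),\qquad S=ae^{-6\gamma m}Z\st_W(\tilde b_1),
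\]
and that $\abs S\sim(R\delta)^{-1}$. By Proposition~\ref{pr:frostman} and \eqref{eq:transv}, we may remove an exponentially small mass from the law of $\sx(kL')$ to obtain a measure $\lambda$, depending only on $k$, which is supported in $[-e^{\eps m},e^{\eps m}]$ and satisfies $\lambda(B(x,\delta))\leq C\delta^{\alpha'}$. Let $\theta$ be the image of $\lambda$ under multiplication by $S$ on the event $\abs S\sim(R\delta)^{-1}$, and let $\theta=0$ elsewhere. This gives independent random measures $\theta_\pm$. Translations do not change $L^1$ norms, so
\[
\norm{\varphi_R*\vartheta}_1\leq\E\norm{\varphi_R*\theta_+*\theta_-}_1+Ce^{-cm}.
\]

Let $\abs\xi\asymp R$, and condition on $f_0,f_1$. By Theorem~\ref{thm:mult}, the variable $t=\log\abs{\xi S}$ falls in any interval of length $\delta^2$ with probability $O(\delta^2)$. In the range $e^t\sim\delta^{-1}$, the function $\abs{\hat\lambda(e^t)}^2$ has derivative $\tO(\delta^{-1})$. By Plancherel's theorem,
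\[
\E\abs{\hat\theta(\xi)}^2\lesssim\delta+\delta\int_{\abs y\lesssim1/\delta}\abs{\hat\lambda(y)}^2\dd y\lesssim\delta^{\alpha'}.
\]
Hence $\E\norm{\varphi_R*\theta_+*\theta_-}_2^2\lesssim R\delta^{2\alpha'}$. Apart from an $L^1$ error $O(\delta)$, this function is supported in an interval of length $\tO((R\delta)^{-1})$. By the Cauchy--Schwarz inequality, its expected $L^1$ norm is $\tO(\delta^{\alpha'-1/2})$. Take $\eps$ small to conclude.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By \eqref{eq:holder}, sets of dimension zero are $\varrho$-null. By Proposition~\ref{pr:dim}, it is therefore enough to show that $\varrho$ is absolutely continuous near every $E_0$ with $\alpha(E_0)>1/2$.

Let $\chi$ be smooth and supported in a neighborhood of $E_0$ on which Proposition~\ref{pr:smooth} holds and $\abs{\gamma-\gamma(E_0)}\leq\eps$. Given a large $R$, choose $n$ with $R\asymp e^{(2\gamma(E_0)+\beta/4)n}$, and apply Proposition~\ref{pr:structure}. In
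\[
\varphi_R*(\chi\varrho)=\E\bigl[\chi(X)\varphi_R(\cdot-X)\bigr],
\]
replace $\chi(X)$ by $\chi(E_1)$, and $X$ by its main term. The error is exponentially small in $L^1$. Now condition on $E_1,a_\pm,A_\pm$, translate by $-E_1$, and dilate by $e^{2\gamma(E_0)n}$. The frequency becomes comparable to $e^{\beta n/4}$, and the coefficients become $\sim1$. For small $\eps$, Proposition~\ref{pr:smooth} gives
\[
\norm{\varphi_R*(\chi\varrho)}_1\leq CR^{-c}.
\]
The Littlewood--Paley series of $\chi\varrho$ thus converges in $L^1$.
\end{proof}

\section{Conclusion}

We end with an application to the Bernoulli model and with some questions that remain open here.

\subsection{The Bernoulli model on wide strips}\label{ss:bernoulli}
At any fixed coupling, widening the strip removes the singular part of the density of states. At any fixed width, a singular part appears at large coupling.

\begin{corollary}
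Let $W\geq2$ and $\mu=\frac12(\delta_\lambda+\delta_{-\lambda})$ with $\lambda>0$. If $2^W>2\lambda+7$, then $\varrho$ is absolutely continuous. If $\log(1+2\lambda)>2^WW\log2$, then $\varrho$ has a nonzero singular part.
\end{corollary}

\begin{proof}
Here $h=W\log2$. On the spectrum, $\norm{g_n}\leq\norm{E-V_n}+1\leq2\lambda+7$, which gives the first assertion.

At the top $E=2+\norm{V^0}+\lambda$ of the spectrum, we have $E-V_t\geq2$, and $E-V_t\geq2+2\lambda$ on slices where the potential is identically $-\lambda$. The matrices $M_t=\sG_{[t,n]}(t,t)$ satisfy $M_t=(E-V_t-M_{t+1})^{-1}$. They therefore have norm at most $1$, and at most $(1+2\lambda)^{-1}$ on those slices. In \eqref{eq:weyl}, $P^{-1}=M_n\dotsm M_1$, and $\tau(g_{(0,n]})$ is an entry of $P^{-1}$. Hence $\gamma(E)\geq2^{-W}\log(1+2\lambda)$. The second assertion follows from the continuity of $\gamma$.
\end{proof}

\subsection{The critical set and higher regularity}
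Theorem~\ref{thm:main} makes no statement about the level set $\{\gamma=h\}$, and we do not know whether it is always $\varrho$-null. Interpolating the last estimate of Section~\ref{sc:ac} with the trivial $L^\infty$ bound shows that near $\varrho$-almost every energy with $\gamma<h$, the density lies in $L^p$ for some $p>1$. The method does not give more than a small fractional derivative. In analogy with Bourgain's conjecture for small coupling on the line \cite{B14}, one may ask whether the density becomes arbitrarily smooth as the width tends to infinity.

\end{document}
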